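\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\be}{{\bf 1}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\sq}{$\square$}
\DeclareMathOperator{\Ve}{Vec}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\FP}{FPdim}
\DeclareMathOperator{\id}{id}
\newcommand{\iHom}{\underline{\Hom}}
\title[Module categories, division algebras and finiteness]{Module categories,
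division algebras and finiteness in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We strengthen Ostrik's theorem that module categories over a fusion category
come from algebras. Over an algebraically closed field of any characteristic,
the algebra can be taken from a list of at most $2^{N(N-1)}$ algebras, where
$N$ is the Frobenius--Perron dimension of the category, and it has good
reduction whenever the category does. This proves Ostrik's finiteness
conjecture for module categories with no separability hypothesis. We also
prove Ocneanu rigidity for braided fusion categories in every characteristic.
\end{abstract}
\maketitle

\section{Introduction}
The main theorem of Ostrik's paper \cite{O1} says that an indecomposable
semisimple module category over a fusion category $\cC$ is the category of
modules over some algebra in $\cC$. It leaves open how many algebras are
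needed. In the same paper, which allows any characteristic, one finds two
finiteness conjectures. Conjecture 1 (Ocneanu rigidity) predicts that a
based ring has finitely many rigid categorifications. Conjecture 2 predicts
that $\cC$ has finitely many indecomposable module categories.

Both were proved by P.~Etingof, D.~Nikshych and V.~Ostrik \cite{ENO} in
characteristic zero, and in characteristic $p$ for categories of nonzero
global dimension. Over an arbitrary fusion category, finiteness is known for
{\em separable} module categories (T.~D\'ecoppet \cite{D}) and, with explicit
bounds, for {\em separable} algebra structures on an object (T.~A.~Azzouz,
M.~Ghosh and S.~Palcoux \cite{AGP}). These results come from the vanishing
of the cohomology which controls first order deformations. Without
separability that cohomology need not vanish, even for $\BZ/p\BZ$-graded
vector spaces. To my knowledge both conjectures have remained open in this
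case.

In this paper we remove the separability hypothesis from Conjecture 2. In
section 2 we describe the relevant algebras by orbits in an affine variety.
In section 3 we show that they always have good reduction (Theorem 1), and
deduce that there are finitely many of them (Theorem 2). Consequently there
are finitely many tensor functors between two fusion categories, and
Brauer--Picard groups of fusion categories are finite. In section 4 we prove
Conjecture 1 for braided categories in any characteristic (Theorem 3).
I was not able to prove Conjecture 1 for categories of global dimension zero
in general.

Several ideas are borrowed. The essential input in sections 2 and 3 is the
semisimplicity criterion of K.~Coulembier, M.~Stroi\'nski and T.~Zorman
\cite{CSZ}. The proof of Theorem 1 is modeled on the theory of maximal orders
and on the reduced fiber theorem of rigid analytic geometry. Closed orbits of
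reductive groups were applied to the reduction of fusion categories by Etingof
\cite{E2}, and counting orbits by B\'ezout's theorem is taken from \cite{AGP}.
A precedent for finiteness without separability is S.~Skryabin's theorem on
coideal subalgebras \cite{Sk}. Section 4 relies on results of Ostrik, Etingof,
S.~Venkatesh, A.~Masuoka and K.~Shimizu, which are recalled where they are
used.

\section{Division algebras}

\subsection{Conventions}
The field $k$ is algebraically closed, of any characteristic. A {\em fusion
category} is a $k$-linear semisimple rigid monoidal category $\cC$ with finite
dimensional Hom-spaces and finitely many simple objects $X_0,\ldots,X_r$,
where $X_0=\be$. We write $X_i^*\simeq X_{i^*}$, $d_i=\FP(X_i)\ge 1$ and
$\FP(\cC)=\sum_id_i^2$. Module categories are $k$-linear and semisimple, with
finite dimensional Hom-spaces. Our general reference is \cite{EGNO}.

For an algebra $A$ in $\cC$ let $\Mod_\cC(A)$ be the category of right
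$A$-modules. The algebra is {\em semisimple} if this category is semisimple,
and {\em connected} if $\Hom(\be,A)=k$.

{\bf Definition 1.} A {\em division algebra} in $\cC$ is a connected
semisimple algebra.

We will use the following two results.

{\bf Theorem A.} (\cite{O1}, Theorem 1 and its Corollary) Let $\cM$ be an
indecomposable module category over a fusion category $\cC$ and let
$M\in\cM$ be simple. Then $A=\iHom(M,M)$ is a division algebra, and
$\iHom(M,-)$ is an equivalence of module categories $\cM\to\Mod_\cC(A)$.

{\bf Theorem B.} (\cite{CSZ}, Theorem 7.1, in the case of fusion categories)
An algebra in a fusion category is semisimple if and only if it has no nonzero
nilpotent two sided ideals.

\subsection{Connected algebras}
Let $A$ be a connected algebra with multiplication $m$. Then $A=\be\oplus A'$
with $\Hom(\be,A')=0$. Let $\eps:A\to\be$ be the projection and put
$\beta=\eps\circ m$. For subobjects $X,Y\subset A$ let $XY$ be the image of
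$X\otimes Y$ under $m$. We call $\beta$ {\em nondegenerate} if $X=0$ is the
only subobject with $\eps(XA)=0$.

{\bf Lemma 1.} For a connected algebra $A$ the following are equivalent:

(a) $A$ is a division algebra;

(b) the only right ideals of $A$ are $0$ and $A$;

(c) $XY\ne 0$ for all nonzero subobjects $X,Y\subset A$;

(d) $A$ has no nonzero two sided ideal $J$ with $JJ=0$;

(e) $\beta$ is nondegenerate.

{\bf Proof.} We have $\End_A(A)=\Hom(\be,A)=k$, so (a) implies (b). If (b)
holds then $(XY)A=X(YA)=XA=A$, which gives (c). Clearly (c) implies (d). The
last nonzero power of a nonzero nilpotent ideal has square zero, so (d)
implies (a) by Theorem B. Finally, a right ideal is proper exactly when it is
killed by $\eps$. Hence the largest subobject $X$ with $\eps(XA)=0$ is the
largest proper right ideal, and (b) is equivalent to (e). \sq

{\bf Remark 1.} The implication (e)$\Rightarrow$(a) answers, for fusion
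categories, the question raised after Proposition 2 of \cite{O1}. It is a
formal consequence of \cite{CSZ}.

{\bf Lemma 2.} If $A$ is a division algebra then $\dim\Hom(X_i,A)\le d_i$ for
all $i$. In particular $\FP(A)\le\FP(\cC)$.

{\bf Proof.} The number $n_i=\dim\Hom(X_i,A)=\dim\Hom_A(X_i\otimes A,A)$ is
the multiplicity of the simple module $A$ in $X_i\otimes A$. Therefore
$n_i\FP(A)\le d_i\FP(A)$. \sq

\subsection{The variety of multiplications}\label{var}
Fix an object $A=\be\oplus A'$, where $A'=\bigoplus_{i\ne0}V_i\otimes X_i$ and
the $V_i$ are vector spaces with chosen bases. A multiplication on $A$ whose
unit is the inclusion of $\be$ is determined by an element of
$$W=\Hom(A'\otimes A',A).$$
The associative ones form a closed subset $\cY\subset W$ given by equations of
degree at most 2. The connected reductive group $G=\prod_{i\ne0}GL(V_i)$ acts
on $\cY$ by $g\cdot m=g\circ m\circ(g^{-1}\otimes g^{-1})$, and its orbits are
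the isomorphism classes of algebra structures on $A$.

Choose generators of the lines $\Hom(X_i\otimes X_{i^*},\be)$. Then $\beta$ is
given by bilinear forms $b_i:V_i\times V_{i^*}\to k$. It is nondegenerate if
and only if $\dim V_i=\dim V_{i^*}$ and $\det b_i\ne0$ for all $i\ne 0$. We
assume these equalities of dimensions and consider the polynomial
$\Delta=\prod_{i\ne0}\det b_i$ on $W$. It satisfies
\begin{equation}\label{weight}
\Delta(g\cdot m)=\Delta(m)\prod_{i\ne0}\det(g_i)^{-2}.
\end{equation}
By Lemma 1 the division algebra structures on $A$ are the points of the
{\em affine} variety
$$\cU=\{m\in\cY\mid\Delta(m)\ne0\}.$$

{\bf Lemma 3.} Every $G$-orbit in $\cU$ is closed in $\cU$.

{\bf Proof.} Suppose that the orbit of $m$ is not closed. By the
Hilbert--Mumford criterion (\cite{K}, Theorem 1.4) there is a one parameter
subgroup $\lambda$ of $G$ such that $m_0=\lim_{t\to0}\lambda(t)\cdot m$ exists
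in $\cU$ and lies outside this orbit. Then $\lambda$ is nontrivial and fixes
$m_0$. So it defines a nontrivial grading $A=\bigoplus_{n\in\BZ}A_n$ of the
division algebra $(A,m_0)$. Choose $n$ with $A_n\ne0$ and $|n|$ maximal. Then
$A_nA_n\subset A_{2n}=0$, contrary to Lemma 1 (c). \sq

\section{Finiteness for module categories}

\subsection{Good reduction}
Let $K$ be an algebraically closed field, complete with respect to a
nontrivial nonarchimedean absolute value. Let $\cO$ be its valuation ring and
$\kappa$ its residue field. The characteristics of $K$ and $\kappa$ may
differ.

{\bf Definition 2.} (cf. \cite{ENO}, section 9) A {\em fusion category over}
$\cO$ is an $\cO$-linear monoidal category $\cC_\cO$ of the following kind.
Its objects are sums $\bigoplus_i\Lambda_i\otimes X_i$, where $X_0=\be$ and
the $\Lambda_i$ are free $\cO$-modules of finite rank. Its morphisms are
collections of linear maps between these modules. The categories $\cC_K$ and
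$\cC_\kappa$ obtained by extension of scalars are required to be fusion
categories.

An {\em order} in a connected algebra $A=\bigoplus_iV_i\otimes X_i$ of $\cC_K$
is a collection of free $\cO$-lattices $\Lambda_i\subset V_i$ such that
$\Lambda_0$ is spanned by the unit and the multiplication of $A$ comes from a
multiplication on $\Lambda=\bigoplus_i\Lambda_i\otimes X_i\in\cC_\cO$. Its
{\em reduction} $\bar\Lambda$ is a connected algebra in $\cC_\kappa$.

{\bf Theorem 1.} Let $\cC_\cO$ be a fusion category over $\cO$. Every division
algebra $A$ in $\cC_K$ contains a unique order whose reduction is a division
algebra.

{\bf Proof.} We use the notation of \ref{var}. If the generators of
$\Hom(X_i\otimes X_{i^*},\be)$ are chosen over $\cO$, then $W$ and $\Delta$
are defined over $\cO$. Let $m\in W(K)$ be the multiplication of $A$. An order
together with bases of its lattices gives a point of
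$(G(K)\cdot m)\cap W(\cO)$, and every such point arises in this way.

(1) Orders exist.

Multiply all the basis vectors of the $V_i$, $i\ne0$, by $c\in K^*$. The
components $A'\otimes A'\to A'$ and $A'\otimes A'\to\be$ of $m$ get multiplied
by $c$ and $c^2$ respectively. For small $|c|$ they become integral.

(2) There is an order $\Lambda$ for which $|\Delta|$ is maximal.

Let $Z$ be the Zariski closure of $G(K)\cdot m$ in $W(K)$. The set
$Z\cap W(\cO)$ is a closed affinoid subvariety of the unit polydisc. By the
maximum modulus principle (\cite{BGR}, 6.2.1, Proposition 4) the function
$|\Delta|$ attains its supremum on this set. The supremum is positive by (1).
By Lemma 3, any point of $Z$ where $\Delta\ne0$ belongs to $G(K)\cdot m$.
This proves (2).

(3) The reduction $\bar\Lambda$ is a division algebra.

If not, then by Lemma 1 it has a two sided ideal $J\ne0$ with $JJ=0$. This
ideal is proper, so it has no summand $\be$. Lifting suitable bases of the
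multiplicity spaces, write $\Lambda=P\oplus Q$ in $\cC_\cO$ with $\bar P=J$
and $\be\subset Q$. The components
\begin{equation}\label{small}
P\otimes P\to P,\quad P\otimes P\to Q,\quad P\otimes Q\to Q,\quad
Q\otimes P\to Q
\end{equation}
of the multiplication reduce to zero. So their finitely many matrix entries
have absolute values at most $\rho$, for some $\rho<1$. The group $|K^*|$ is
dense, so we can choose $c\in K^*$ with $\rho\le|c|^2<1$.

Replace $\Lambda$ by $c^{-1}P\oplus Q$. The components (\ref{small}) are
multiplied by $c^{-1}$, $c^{-2}$, $c^{-1}$, $c^{-1}$ and remain integral. The
component $Q\otimes Q\to P$ is multiplied by $c$, and the remaining three are
unchanged. Thus we get another order. By (\ref{weight}), $|\Delta|$ has been
multiplied by $|c|^{-2\ell}>1$, where $\ell$ is the length of $J$. This
contradicts (2).

(4) Uniqueness.

Let $\Lambda$ be any order whose reduction is a division algebra. For
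$X\in\cC_\cO$ the lattice $\Hom(X,\Lambda)$ defines a norm
$\|\cdot\|_\Lambda$ on $\Hom(X_K,A)$. For $a:X_K\to A$ let
$a_n:X_K^{\otimes n}\to A$ be the product of $n$ copies of $a$. If
$\|a\|_\Lambda=1$, then $a$ has nonzero reduction, and so does $a_n$ by
Lemma 1 (c). Rescaling, we get $\|a_n\|_\Lambda=\|a\|_\Lambda^n$ for all $a$.
The norms attached to two orders differ by a factor which is bounded
independently of $X$. Hence $\|a\|_\Lambda=\lim_n\|a_n\|_\Lambda^{1/n}$ does
not depend on $\Lambda$. Taking $X=X_i$ we see that $\Lambda_i$ does not
depend on $\Lambda$ either. \sq

{\bf Remark 2.} By Theorem A, every indecomposable module category over
$\cC_K$ is therefore given by an algebra over $\cO$ whose reduction is
semisimple. For lifts of categories of nonzero global dimension, reduction of
invertible bimodule categories and of certain classes of tensor functors was
established in \cite{E2}. Theorem 1 puts no condition on the global dimension
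or on the module category.

\subsection{Main Theorem}
We now return to a fusion category $\cC$ over $k$.

{\bf Theorem 2.} Let $\cC$ be a fusion category over an algebraically closed
field $k$ of any characteristic and let $N=\FP(\cC)$. Up to isomorphism there
are only finitely many division algebras $A_1,\ldots,A_s$ in $\cC$, and
$$s\le 2^{N(N-1)}.$$
Every indecomposable module category over $\cC$ is equivalent to one of the
categories $\Mod_\cC(A_j)$. The same list of algebras serves over every
algebraically closed extension of $k$.

{\bf Proof.} Fix an object $A$ as in \ref{var}.

(1) Every $G$-invariant regular function $h$ on $\cU$ is constant on each
irreducible component $\cU_1$ of $\cU$.

Otherwise $h$ is a transcendental element of the field $k(\cU_1)$. Complete it
to a transcendence basis $h,y_1,\ldots,y_n$. On $k(h,y_1,\ldots,y_n)$ take the
absolute value which is trivial on $k(y_1,\ldots,y_n)$ and has $|h|=2$. Extend
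it to the algebraic closure of $k(\cU_1)$ and let $K$ be the completion. This
field is algebraically closed and $k\subset\cO$, so $\cC\otimes_k\cO$ is a
fusion category over $\cO$.

The generic point of $\cU_1$ gives a point $m\in\cU(K)$, that is a division
algebra in $\cC\otimes_kK$, with $|h(m)|=2$. By Theorem 1 there is $g\in G(K)$
such that $g\cdot m$ has coordinates in $\cO$ and $\Delta(g\cdot m)$ is a unit
of $\cO$. Since $h$ is a polynomial over $k$ in the coordinates and
$\Delta^{-1}$, we get $h(m)=h(g\cdot m)\in\cO$. This is a contradiction.

(2) The orbits in $\cU$ are its irreducible components.

The group $G$ is connected, so it preserves each component. It is reductive,
so invariant functions separate disjoint closed invariant subsets of the
affine variety $\cU$. This holds in any characteristic by Haboush's theorem,
see \cite{MFK}, Appendix to Chapter 1. By Lemma 3 and (1), a component cannot
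contain two orbits.

(3) The bound.

Suppose that $\cU$ is nonempty. By Lemma 2,
$$\dim W=\sum_l\dim\Hom(X_l,A)\,[A'\otimes A':X_l]\le\FP(A'\otimes A')
\le(N-1)^2.$$
A subset of an affine $n$-space given by equations of degree at most 2 has at
most $2^n$ irreducible components (the B\'ezout inequality \cite{H}, see also
\cite{AGP}, section 4). As $\cU$ is open in $\cY$, step (2) shows that $A$ has
at most $2^{(N-1)^2}$ division algebra structures up to isomorphism. By
Lemma 2 again, the number of objects $A$ with $\cU\ne\emptyset$ is at most
$$\prod_{i\ne0}(\lfloor d_i\rfloor+1)\le\prod_{i\ne0}2^{d_i}\le2^{N-1}.$$
Multiplying the two estimates we get the bound on $s$.

The statement on module categories now follows from Theorem A. If
$k'\supset k$ is algebraically closed, every irreducible component of
$\cU_{k'}$ contains a $k$-point, so the last statement follows from (2)
applied over $k'$. \sq

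{\bf Corollary 1.} Conjecture 2 of \cite{O1} is true: a semisimple rigid
monoidal category over $k$ with finitely many simple objects has finitely many
indecomposable module categories.

{\bf Proof.} It remains to allow a unit object $\be=\bigoplus_u\be_u$ with
several simple summands. Let $M$ be a simple object of an indecomposable
module category $\cM$. Then $\be_u\otimes M=M$ for one $u$, and
$A=\iHom(M,M)$ is a connected algebra in the fusion category
$\cC_u=\be_u\otimes\cC\otimes\be_u$. We have $\cM\simeq\Mod_\cC(A)$ by
\cite{EGNO}, Theorem 7.10.1. The direct summand $\Mod_{\cC_u}(A)$ of this
category is semisimple, so $A$ is one of the finitely many division algebras
in $\cC_u$. \sq

{\bf Examples.} (i) Let $k$ have characteristic $p$ and let $\cC$ be the
category of $\BZ/p\BZ$-graded spaces. The group algebra $k[x]/(x^p-1)$ is a
division algebra in $\cC$. The relation $x^p=1+t$ defines a nontrivial
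deformation of it over $k[t]/(t^2)$. Thus the first order rigidity used in
\cite{ENO, AGP} is false in the generality of Theorem 2.

(ii) Semisimplicity of $\cC$ cannot be dropped. The representation category
of Sweedler's Hopf algebra is a finite tensor category with a continuous
family of semisimple module categories, see \cite{EO}, section 4.

\subsection{Tensor functors}
Here are some consequences of Theorem 2, all valid in any characteristic.

{\bf Corollary 2.} Let $\cC$ and $\cD$ be fusion categories over $k$.

(i) There are finitely many tensor functors $\cC\to\cD$ up to monoidal
isomorphism. In particular $\cC$ has finitely many tensor autoequivalences and
finitely many fiber functors.

(ii) The Brauer--Picard group of $\cC$ is finite, and only finitely many
tensor categories are Morita equivalent to $\cC$.

(iii) The category $\cC$ has finitely many braidings.

{\bf Proof.} (i) A tensor functor $F$ makes $\cD$ into an indecomposable
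$(\cC,\cD)$-bimodule category, that is a module category over the fusion
category $\cC\boxtimes\cD^{op}$ (here $op$ reverses the tensor product). By
Theorem 2 it is enough to see that this bimodule category, together with its
simple object $\be$, determines $F$. Suppose that an equivalence between the
bimodule categories attached to $F$ and $F'$ takes $\be$ to $\be$. As a right
$\cD$-module functor it is isomorphic to the identity. Its left $\cC$-module
structure is then a monoidal isomorphism between $F$ and $F'$.

(ii) Exact module categories over a fusion category are semisimple. So we can
apply Theorem 2 to $\cC\boxtimes\cC^{op}$ and to $\cC$.

(iii) A braiding $c$ makes $\otimes:\cC\boxtimes\cC\to\cC$ into a tensor
functor, with structure morphisms $\id\otimes c\otimes\id$. Let $\eta$ be a
monoidal isomorphism between the functors attached to $c$ and $c'$. Put
$u_X=\eta_{X\boxtimes\be}$ and $v_Y=\eta_{\be\boxtimes Y}$. Multiplying
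$X\boxtimes\be$ and $\be\boxtimes Y$ in the two possible orders we find
$\eta_{X\boxtimes Y}=u_X\otimes v_Y$ and
$c'_{Y,X}(v_Y\otimes u_X)=(u_X\otimes v_Y)c_{Y,X}$. By naturality $c=c'$. Now
apply (i). \sq

\section{Ocneanu rigidity for braided categories}
In this section $k$ has characteristic $p>0$. We first treat symmetric
categories and then show that the deformations of a braided category are
controlled by its M\"uger center.

\subsection{Deformations}\label{def}
We recall the setting of \cite{ENO}, section 7. A based ring $R$ with
structure constants $N_{ij}^l$ determines a semisimple category with a
bifunctor $\otimes$. The invertible solutions of the pentagon equation form a
scheme of finite type. It is acted on by the {\em gauge group}
$\Gamma=\prod GL(N_{ij}^l)$ of automorphisms of the bifunctor, and points of
one orbit give equivalent monoidal categories.

For a fusion category $\cC$ let $C^n(\cC)$ be the space of natural
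endomorphisms of the $n$-fold tensor product. These spaces form the
Davydov--Yetter complex, with differential
\begin{multline*}
(d\xi)_{Y_0,\ldots,Y_n}=\id\otimes\,\xi_{Y_1,\ldots,Y_n}+\sum_{i=1}^n(-1)^i
\xi_{Y_0,\ldots,Y_{i-1}\otimes Y_i,\ldots,Y_n}\\
+(-1)^{n+1}\xi_{Y_0,\ldots,Y_{n-1}}\otimes\id
\end{multline*}
and cohomology $H^n(\cC)$. The tangent space to our scheme at $\cC$ is the
space of 3-cocycles. The Lie algebra of $\Gamma$ is $C^2(\cC)$, and it maps to
the tangent space by $d$.

Suppose that a smooth algebraic group acts on a scheme of finite type. Call a
point {\em rigid} if the Lie algebra maps onto its tangent space. The orbit of
a rigid point is smooth and has the same tangent space as the scheme, so it is
open. Therefore {\em the rigid points form finitely many orbits}.

\subsection{Symmetric categories}
Let $\Ver_p$ be the Verlinde category, with simple objects
$L_1=\be,\ldots,L_{p-1}$. We have $\Ver_2=\Ve_k$. For odd $p$ the object
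$L_{p-1}$ is an odd line, and $\Ver_3$ is the category of super vector spaces.
We need three facts.

(F1) Every symmetric fusion category has a symmetric tensor functor to
$\Ver_p$ (\cite{O2}, Theorem 1.5).

(F2) For odd $p$, a commutative Hopf algebra of finite length in $\Ver_p$ is
isomorphic as an algebra to $H_0\otimes S(V)$. Here $H_0$ is an ordinary
finite dimensional commutative Hopf algebra and $\Hom(V,\be)=0$ (\cite{V},
section 7, and \cite{M2}; for $p=3$ see \cite{M1}).

(F3) For $2\le m\le p-2$ the algebra $S(L_m)$ is $(p-m,m)$-Koszul. Thus the
Koszul complex $S(L_m)\otimes\wedge^jL_m$, $0\le j\le m$, has homology $\be$
for $j=0$, has homology $S^{p-m}L_m\otimes\wedge^mL_m$ for $j=m$, and is exact
elsewhere (\cite{E1}, section 5).

For a commutative augmented algebra $H$ in a symmetric fusion category, let
$T_\bullet(H)=\Tor_\bullet^H(\be,\be)$ be the homology of the bar complex
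$H^{\otimes\bullet}$. It is a graded commutative algebra under the shuffle
product. Put $Q(H)=T_3(H)/T_1(H)T_2(H)$.

{\bf Lemma 4.} Let $p$ be odd and let $H$ be a commutative Hopf algebra in a
symmetric fusion category, augmented by its counit. Then $\Hom(Q(H),\be)=0$.

{\bf Proof.} The functor of (F1) commutes with $Q$, so we may assume that
$H\in\Ver_p$. Write $H=H_0\otimes S(V)$ as in (F2). The counit vanishes on
$V$, since $\Hom(V,\be)=0$. Only the local ring of $H_0$ at the augmentation
contributes to $\Tor$, and this ring is a tensor product of algebras
$k[x]/(x^{p^e})$, see \cite{W}, 14.4. By the K\"unneth formula
$Q(H_1\otimes H_2)=Q(H_1)\oplus Q(H_2)$. So there are three cases to consider.

For $k[x]/(x^{p^e})$, $e\ge1$, the algebra $T_\bullet$ is the tensor product
of an exterior algebra on a generator of degree 1 and a divided power algebra
on a generator of degree 2. Hence $Q=0$.

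For $S(L_{p-1})=\be\oplus L_{p-1}$ the normalized bar complex has zero
differential. So $T_3=L_{p-1}^{\otimes3}=L_{p-1}$, which is simple and
different from $\be$.

For $S(L_m)$ with $2\le m\le p-2$ we have $p\ge5$. By (F3) the Koszul complex
is the beginning of the minimal resolution of $\be$. If $m\ge3$, then
$T_3=\wedge^3L_m$. This is the image of the antisymmetrizer, which is the
shuffle product $T_1^{\otimes3}\to T_3$, so $Q=0$. If $m=2$, then
$T_3=S^{p-2}L_2\otimes\wedge^2L_2=L_{p-1}$. \sq

{\bf Proposition 1.} There are finitely many symmetric fusion categories over
$k$ with a given Grothendieck ring.

{\bf Proof.} Let $\cE$ be such a category. If $p=2$, then by (F1) it is the
representation category of a linearly reductive finite group scheme of order
$\FP(\cE)$. By Nagata's theorem (\cite{DG}, IV, \S3, 3.6) this group scheme is
a semidirect product of a finite group and a diagonalizable group scheme.
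There are finitely many of these of each order.

Let $p$ be odd. We show that $\cE$ is a rigid point for the action of $\Gamma$
on the scheme of pairs $(a,c)$ consisting of an associativity constraint and a
symmetry. A tangent vector is a pair $(a(1+t\xi),c(1+t\eta))$ over
$k[t]/(t^2)$, where $\xi\in C^3(\cE)$ is a cocycle and $\eta\in C^2(\cE)$. We
use the symmetry of $\cE$ to identify tensor products which differ by the
order of factors. The condition $c^2=1$ gives $\eta_{X,Y}=-\eta_{Y,X}$. An
element $j\in C^2(\cE)$ of the Lie algebra changes $\xi$ by $dj$ and changes
$\eta_{X,Y}$, up to a fixed sign, by $j_{X,Y}-j_{Y,X}$. Since $2$ is
invertible we can arrange that $\eta=0$. The hexagon axiom then reads
\begin{equation}\label{shuffle}
\xi_{X,Y,Z}-\xi_{Y,X,Z}+\xi_{Y,Z,X}=0.
\end{equation}

Let $H=\int^{X}X^*\otimes X=\bigoplus_iX_i^*\otimes X_i$ be the coordinate
algebra of the fundamental group of $\cE$. It is a commutative Hopf algebra in
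$\cE$, whose product is induced by $\otimes$ and whose counit is given by
evaluation. The universal property of the coend gives
$C^n(\cE)=\Hom(H^{\otimes n},\be)$. This identification is compatible with
permutations and takes $d$ to the transpose of the bar differential. As $\cE$
is semisimple, $H^3(\cE)=\Hom(T_3(H),\be)$. Equation (\ref{shuffle}) says that
$\xi$ kills the image of the shuffle product
$H\otimes H^{\otimes2}\to H^{\otimes3}$. So the class of $\xi$ factors through
$Q(H)$, and it is zero by Lemma 4.

Thus after another gauge transformation $\xi=0$, while $\eta$ may again be
nonzero. Now the hexagon axioms give
$\eta_{X,Y\otimes Z}=\eta_{X,Y}+\eta_{X,Z}$ and
$\eta_{X\otimes Y,Z}=\eta_{X,Z}+\eta_{Y,Z}$, whence $d\eta=0$. One of the
elements $j=\pm\eta/2$ therefore removes $\eta$ and keeps $\xi=0$. So the
point is rigid, and the Proposition follows from \ref{def}. \sq

\subsection{The M\"uger center}
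For a tensor subcategory $\cS$ of a braided category, let $\cS'$ be the
subcategory of objects whose double braiding with all objects of $\cS$ is
trivial. Tensor subcategories are full and closed under subquotients. We use
two more facts.

(F4) A tensor functor between finite tensor categories takes projective
objects to projective objects, provided that it is {\em surjective}, that is
every object of the target is a subquotient of an object in the image
(\cite{EO}, Theorem 2.5).

(F5) In the Drinfeld center of a finite tensor category, every tensor
subcategory satisfies $\cS''=\cS$ (\cite{Sh}, Theorem 4.9).

{\bf Proposition 2.} Let $\cC$ be a braided fusion category and let
$\cE=\cC'$ be its M\"uger center. The restriction map $H^n(\cC)\to H^n(\cE)$
is an isomorphism for all $n$.

{\bf Proof.} Let $\cZ$ be the Drinfeld center of $\cC$. Let $\cZ_\cE$ be the
category of pairs $(Y,\sigma)$, where $Y\in\cC$ and
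$\sigma_X:Y\otimes X\to X\otimes Y$ is a half-braiding defined for $X\in\cE$
only. Both are finite tensor categories, in general not semisimple. Let
$\Res:\cZ\to\cZ_\cE$ be the forgetful tensor functor, and let $B\in\cZ$ be the
value of its right adjoint on $\be$. We have the unit $u:\be\to B$ and the
counit $\phi:\Res B\to\be$.

(1) The restriction map is identified with
$u_*:\Ext^n_\cZ(\be,\be)\to\Ext^n_\cZ(\be,B)$.

The forgetful functors from $\cZ$ and $\cZ_\cE$ to $\cC$ have left adjoints
$$I(Y)=\bigoplus_{X_i\in\cC}X_i^*\otimes Y\otimes X_i,\qquad
I_\cE(Y)=\bigoplus_{X_i\in\cE}X_i^*\otimes Y\otimes X_i.$$
They take projective values, because $\cC$ is semisimple. So the bar
resolutions $P_n=I^{n+1}(\be)$ and $P^\cE_n=I_\cE^{n+1}(\be)$ are projective
resolutions of $\be$. The adjunctions identify $\Hom_\cZ(P_\bullet,\be)$ with
$C^\bullet(\cC)$ and $\Hom_{\cZ_\cE}(P^\cE_\bullet,\be)$ with
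$C^\bullet(\cE)$. This is the description of the Davydov--Yetter complex in
\cite{GHS}, applied to the identity of $\cC$ and to the inclusion
$\cE\subset\cC$. The inclusion of monads $I_\cE\subset I$ gives a morphism of
resolutions $P^\cE_\bullet\to\Res P_\bullet$, and restriction of cochains is
the composition
$$\Hom_\cZ(P_\bullet,\be)\to\Hom_{\cZ_\cE}(\Res P_\bullet,\be)\to
\Hom_{\cZ_\cE}(P^\cE_\bullet,\be).$$
Each $Y\in\cZ_\cE$ is a quotient of $I_\cE(Y)\subset\Res I(Y)$, so $\Res$ is
surjective. By (F4) the resolution $\Res P_\bullet$ is projective, and the
second arrow is a quasi-isomorphism. The middle complex equals
$\Hom_\cZ(P_\bullet,B)$, and the first arrow is $u_*$.

(2) The centralizer $\cS$ of $\cE$ in $\cZ$ is semisimple, and $\cS'=\cE$.

The braiding $c$ and its reverse give two embeddings of $\cC$ into $\cZ$,
with images $\cC_+$ and $\cC_-$. They agree on $\cE$, and in this way we view
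$\cE$ inside $\cZ$. Directly from the definitions, $\cC_+'=\cC_-$,
$\cC_-'=\cC_+$ and $\cC_+\cap\cC_-=\cE$. Let $\cS_0$ be the tensor subcategory
generated by $\cC_+$ and $\cC_-$. Then $\cS_0'=\cE$, so $\cS=\cS_0$ by (F5).
The tensor functor $\cC_+\boxtimes\cC_-\to\cS_0$ is surjective. By (F4) the
unit object of $\cS_0$ is projective, which means that $\cS_0$ is semisimple.

(3) The object $B$ lies in $\cS$.

Fix $X\in\cE$. For $(Y,\sigma)\in\cZ_\cE$ put
$\mu_Y=c_{X,Y}\sigma_X\in\End_\cC(Y\otimes X)$. This is natural in
$(Y,\sigma)$ and $\mu_\be=\id$, so
$(\phi\otimes\id_X)\mu_B=\phi\otimes\id_X$. Here $\mu_B$ is the double
braiding of $B$ and $X$, a morphism in $\cZ$. By adjunction and rigidity,
composition with $\phi\otimes\id_X$ is a bijection
$$\Hom_\cZ(B\otimes X,B\otimes X)\to\Hom_{\cZ_\cE}(\Res(B\otimes X),\Res X).$$
Hence $\mu_B=\id$.

(4) If $Y\in\cS$ is simple and $Y\notin\cE$, then $\Ext^n_\cZ(\be,Y)=0$ for
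all $n$.

By (2) there is $X\in\cS$ whose double braiding with $Y$ is nontrivial. For
$M\in\cZ$ let $\mu_M$ be the double braiding on $M\otimes X$, and let
$\nu_M:M\to M\otimes X\otimes X^*$ be the morphism adjoint to $\mu_M-\id$.
Then $\nu$ is a natural transformation of exact functors, and $\nu_\be=0$. So
for $\alpha\in\Ext^n_\cZ(\be,Y)$ we have
$$\nu_Y\circ\alpha=(\alpha\otimes\id_{X\otimes X^*})\circ\nu_\be=0.$$
But $\nu_Y$ is a nonzero morphism from a simple object in the semisimple
category $\cS$, so it is a split monomorphism. Hence $\alpha=0$.

By (2) and (3) the object $B$ is semisimple. For $Y\in\cE$ we have
$\Hom_\cZ(Y,B)=\Hom_{\cZ_\cE}(\Res Y,\be)=\Hom_\cE(Y,\be)$. Therefore $B$ is
the direct sum of $u(\be)$ and of simple objects as in (4). So $u_*$ is an
isomorphism, and (1) completes the proof. \sq

\subsection{Finiteness}
We can now combine the two Propositions with Corollary 2.

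{\bf Theorem 3.} Over an algebraically closed field of any characteristic
there are, up to braided equivalence, only finitely many braided fusion
categories with a given Grothendieck ring.

{\bf Proof.} In characteristic zero this is contained in \cite{ENO}, so let
$p>0$. Let $\cC$ be a braided fusion category with Grothendieck ring $R$ and
M\"uger center $\cE$. There are finitely many possibilities for the based
subring $R_0=K_0(\cE)$. By Proposition 1 we can apply a gauge transformation
after which the associativity constraint $a_0$ of $\cE$ belongs to a fixed
finite set. Fix $R_0$ and $a_0$.

Consider the scheme of associativity constraints for $R$ which restrict to
$a_0$. It is acted on by the group $\Gamma_0\subset\Gamma$ of gauge
transformations which are trivial on pairs of objects of $\cE$. Let
$D^\bullet$ be the kernel of the restriction map
$C^\bullet(\cC)\to C^\bullet(\cE)$. The tangent space at $\cC$ consists of the
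cocycles in $D^3$, and the Lie algebra of $\Gamma_0$ is $D^2$. The restriction
map is surjective, since a cochain can be prescribed arbitrarily on tuples of
simple objects. By Proposition 2 the complex $D^\bullet$ is acyclic. Thus
$\cC$ is a rigid point, and by \ref{def} there are finitely many possibilities
for the monoidal category $\cC$. Each of them has finitely many braidings by
Corollary 2 (iii). \sq

{\bf Corollary 3.} In any characteristic there are only finitely many

(i) fusion categories of a given Frobenius--Perron dimension which are Morita
equivalent to a braided fusion category;

(ii) semisimple quasitriangular Hopf algebras of a given dimension.

{\bf Proof.} The rank and the fusion coefficients of a fusion category $\cC$
are at most $\FP(\cC)$. So Theorem 3 gives finitely many braided fusion
categories of each Frobenius--Perron dimension. This dimension is a Morita
invariant, so (i) follows from Corollary 2 (ii). A Hopf algebra $H$ as in (ii)
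is determined by the braided fusion category $\Rep(H)$, which has dimension
$\dim H$, together with a fiber functor. So (ii) follows from
Corollary 2 (i). \sq

{\bf Remark 3.} The finiteness theorem of D.~\c{S}tefan \cite{St} concerns
Hopf algebras which are both semisimple and cosemisimple. Corollary 3 (ii)
does not assume cosemisimplicity.

\subsection{Problems}
Two questions are not settled here.

(i) Is Conjecture 1 of \cite{O1} true for all fusion categories of global
dimension zero? The method of section 3 does not carry over directly. It is
insensitive to the characteristic of $K$, whereas fusion categories themselves
can have bad reduction in mixed characteristic, see \cite{EG}.

(ii) What is the largest number of indecomposable module categories over a
fusion category of dimension $N$? I do not expect the bound of Theorem 2 to
be sharp. It cannot be replaced by a polynomial: for $(\BZ/2\BZ)^n$-graded
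spaces $N=2^n$, and the subgroups give at least $2^{\lfloor n^2/4\rfloor}$
inequivalent module categories.

\end{document}
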